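\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{Question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\title{Degeneration of Calabi-Yau metrics and the rate of convergence to the non-archimedean limit}
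\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every polarised degeneration of Calabi-Yau $n$-folds with an essential skeleton of positive dimension, we prove that the Calabi-Yau potentials converge uniformly to their non-archimedean limit at the rate of an explicit power of $1/|\log|t||$. The Monge-Amp\`ere energy converges at the optimal rate $1/|\log|t||$ in the large complex structure limit, and within a factor $\log|\log|t||$ of this rate in general. The main new ingredient is an arithmetic lower bound for the Taylor coefficients of a Vandermonde type determinant.
\end{abstract}

\section{Introduction}

Let $X\to\mathbb{D}^*$ be a smooth projective family of connected $n$-dimensional Calabi-Yau (CY) manifolds, defined over the convergent Laurent series and polarised by a relatively ample line bundle $L$. We assume that the essential skeleton $Sk(X)$ has dimension $m\geq 1$. After a finite base change, and after replacing $L$ by a power, we fix a semistable SNC model $\mathcal{X}\subset\mathbb{P}^M\times\mathbb{D}$ with $L=\mathcal{O}(1)$, in which intersections of components of the central fibre are connected. Let $\Delta\supset Sk(X)$ be its dual complex, and $\Log:X_t\to\Delta$ the logarithm map.

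We write the CY metric in $c_1(L)$ as $\omega_{CY,t}=\omega+dd^c\phi_t$, where $\omega$ is the Fubini-Study form, and we denote its normalised volume measure by $\mu_t$. The non-archimedean (NA) counterpart of $\phi_t$ is the potential $\phi_0$, relative to the model metric, whose NA Monge-Amp\`ere measure is the Lebesgue type probability measure $\mu_0$ on $Sk(X)$ \cite{BFJ2,BGJKM}. We normalise
\[
\int\phi_t\,d\mu_t=0,\qquad \int\phi_0\,d\mu_0=0,\qquad\text{and put}\quad s=|\log|t||.
\]
The following is known about the limit $t\to 0$.

\begin{itemize}
\item Boucksom-Jonsson \cite{BJ} proved that $\mu_t\to\mu_0$ in the hybrid topology, and raised the question of convergence for the potentials.

\item Y. Li \cite[Thm. 1.2]{Li25} proved that $\phi_t/s\to\phi_0$ in the $C^0$-hybrid topology. His proof extracts a diagonal subsequence and identifies the limit by uniqueness, so it gives no rate.

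\item For $m=n$, the valuatively independent bases of Blum-Liu \cite{BL} allowed Li \cite{Li26} to prove the metric SYZ conjecture, with smooth convergence to a semi-flat metric in the generic region. This convergence is again qualitative.

\item For special families, gluing constructions give precise asymptotics \cite{GW,SZ}.
\end{itemize}

To our knowledge no rate was known for a general degeneration. To state one, we must transfer $\phi_0$ to $X_t$. By the domination principle \cite[Lemma 8.4]{BFJ2}, $\phi_0$ is the largest NA psh potential bounded by $\phi_0$ on $\Delta$. We make the same construction on $X_t$:
\begin{equation}\label{eqn:transfer}
\phi_{0,t}=\sup\{u/s:\ u\text{ is $\omega$-psh on }X_t,\ u/s\leq\phi_0\circ\Log\}.
\end{equation}
Throughout the paper
\[
\epsilon=\frac1s\quad\text{if }m=n,\qquad\qquad\epsilon=\frac{\log s}{s}\quad\text{if }m<n .
\]
Our main result is

\begin{thm}\label{thm:main}
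There is a constant $C$ such that the following hold for all small $t\neq0$.
\begin{enumerate}
\item[(i)] $\sup_{X_t}|\phi_t/s-\phi_{0,t}|\leq C\epsilon^{1/(n+1)}$.
\item[(ii)] $|\phi_t/s-\phi_0\circ\Log|\leq C\epsilon^{1/(m+1)}$ outside a set of $\mu_t$-measure at most $e^{-\sqrt s}$.
\item[(iii)] $\norm{\phi_t/s-\phi_0\circ\Log}_{L^2(\mu_t)}\leq C\epsilon^{1/2}$.
\end{enumerate}
\end{thm}

\begin{rmk}
The proof does not use \cite[Thm. 1.2]{Li25}, and part (i) recovers that theorem. Any NA Fubini-Study potential below $\phi_0$ gives a competitor in (\ref{eqn:transfer}) up to $O(1/s)$, which bounds $\phi_t/s$ from below. The upper bound $\phi_t/s\leq\phi_0\circ\Log+o(1)$ holds on arbitrarily high models (after base change), and along these the composite of $\phi_0$ with the retraction tends uniformly to $\phi_0$.
\end{rmk}

Theorem \ref{thm:main} rests on an estimate for the Monge-Amp\`ere energies $\E_t$ and $\E_0$, whose definitions are recalled in Section \ref{sect:energy}.

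\begin{thm}\label{thm:energy}
For all small $t\neq 0$ we have $|\E_t(\phi_t)/s-\E_0(\phi_0)|\leq C\epsilon$.
\end{thm}

The rate $1/s$ is the best possible here, because a smooth change of the reference metric on $\mathcal{X}$ already moves $\E_t(\phi_t)/s$ by this order. We do not obtain the rate $1/s$ for the potentials themselves; see Section \ref{sect:discussion}.

\begin{cor}\label{cor:SYZ}
Let $m=n$. There is an open subset $O\subset Sk(X)$ of full measure with the following property. Over each compact subset of $O$, the metric $\omega_{CY,t}/s$ differs from the semi-flat metric defined by $\phi_0$ by $O(s^{-1/2})$, in every $C^k$-norm of the semi-flat metric.
\end{cor}

The proof has three steps.

\begin{itemize}
\item By Berman-Boucksom \cite{BB} and Boucksom-Eriksson \cite{BE}, both energies are growth rates of a determinant $D$ formed from $N$ sections of $lL$, as $l\to\infty$. We compare $\log|D|$ on $X_t$ with its tropicalisation, \emph{uniformly in $l$}. The upper bound is a maximum principle. The lower bound could fail if the leading Taylor coefficients of $D$ were extremely small.

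\item We exclude this by arithmetic. After the family is spread out over $\Q$, these coefficients become algebraic functions of auxiliary parameters, with height $O(lN)$. A Liouville type inequality bounds them from below on average over the parameters.

\item Ricci-flatness removes the average. By Schumacher's formula, the minimum of the variational functional is almost superharmonic in the parameters. The energy estimate is then converted into estimates on the potentials.
\end{itemize}

\textbf{Organization}. Section \ref{sect:recap} collects the background. Section \ref{sect:profile} attaches to each K\"ahler potential a Lipschitz function on $\Delta$, with bounded error. Section \ref{sect:det} studies the determinant. Theorem \ref{thm:energy} is proved in Section \ref{sect:energyconv}, and Theorem \ref{thm:main} and Corollary \ref{cor:SYZ} in Section \ref{sect:potential}. Section \ref{sect:discussion} discusses what remains open.

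\section{Recap: models, measures and energy}\label{sect:recap}

We write $K=\C(\!(t)\!)$, $V=(L^n)$ and $dd^c=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$. The homogeneous coordinates are $Z_0,\dots,Z_M$, and $h$ is the Fubini-Study metric on $\mathcal{O}(1)$.

\subsection{Charts and dual complex}

Write $\mathcal{X}_0=\sum_{i\in I}E_i$ and $E_J=\bigcap_{i\in J}E_i$. Then $\Delta\subset\R^I$ is the union of the standard simplices $\Delta_J$ with $E_J\neq\emptyset$. It embeds in $X_K^{an}$ by the monomial valuations $val_x$.

A \emph{chart} is centred at a point of $\mathcal{X}_0$ lying on exactly $k+1$ components. It consists of coordinates on a small polydisc $\{|z_i|<5r\}$, $r<1/5$, with $t=z_0\cdots z_k$. We take algebraic coordinates $z_i=G_i/G$, where $G,G_0,\dots,G_n$ are homogeneous polynomials of a common degree $A$ with coefficients in $\C\{t\}$. We require that $G$ and some $Z_{i_0}$ have no zero on the polydisc, and we trivialise $\mathcal{O}(1)$ by $Z_{i_0}$. The corresponding local potential $\phi_h$ of $\omega$ is bounded on $\{|z_i|<4r\}$.

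We fix finitely many charts, such that the polydiscs $\{|z_i|<r\}$ cover $\mathcal{X}_0$ and every open stratum contains a centre. The logarithm map \cite[Section 2]{BJ} is continuous, and in each chart
\[
s\Log=(-\log|z_0|,\dots,-\log|z_k|,0,\dots,0)+O(1).
\]

An exponent $\alpha\in\mathbb{N}^{n+1}$ is \emph{reduced} if $\min(\alpha_0,\dots,\alpha_k)=0$. A section $\sigma\in H^0(X_K,lL)$ has a unique expansion $\sum c_\alpha z^\alpha$ over reduced exponents, with $c_\alpha\in K$. For $x$ in the closed face of the chart,
\begin{equation}\label{eqn:val}
val_x(\sigma)=\min_\alpha\Big(val(c_\alpha)+\sum_{i\leq k}\alpha_ix_i\Big).
\end{equation}

We normalise the relative holomorphic volume form $\Omega$ so that its divisor on $\mathcal{X}$ is $\sum d_iE_i$ with $\min d_i=0$. Then $Sk(X)$ is the subcomplex spanned by the vertices with $d_i=0$. It is connected and of pure dimension $m$ \cite[Thm. 4.2.4]{NX}.

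\subsection{Spreading out over $\Q$}

By N\'eron desingularisation \cite[Section 3.6]{BLR}, $\C\{t\}$ is a filtered colimit of smooth $\Q[t]$-algebras. The model, the divisors $E_i$, the form $\Omega$ with its divisor, and the \'etale maps defining the charts are data of finite presentation, so they descend to one of these algebras. We obtain a $\Q$-variety $S$ smooth over the $t$-line, a flat family $\mathcal{Y}\subset\mathbb{P}^M\times S$ defined over $\Q$, and a holomorphic arc in $S(\C)$ along which $\mathcal{Y}$ restricts to $\mathcal{X}$.

Choose \'etale coordinates $b=(t,a)=(t,a_1,\dots,a_p)$ on $S$, defined over $\Q$. The arc is $t\mapsto(t,a(t))$, and we put $a^*=a(0)$. From now on $S$ denotes a small polydisc around $(0,a^*)$. Each chart extends to a chart $\{|z_i|<4r,\ (t,a)\in S\}$ of $\mathcal{Y}$ with coordinates $(z,a)$, and the parts $\{|z_i|<r\}$ cover $\mathcal{Y}$. For $t\neq0$ the fibre $Y_b$ is a CY manifold with a logarithm map to $\Delta$, and $X_t=Y_{(t,a(t))}$.

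\emph{All constants $C$ are independent of $b$ and of the degree $l$}, and $t$ is always small.

\subsection{Volume form asymptote}

Let $g_b$ be the metric on $Y_b$ induced by a fixed Hermitian metric on the relative logarithmic tangent bundle. In each chart it is uniformly equivalent to $\sum_1^k|d\log z_i|^2+\sum_{k+1}^n|dz_i|^2$, and
\begin{equation}\label{eqn:Omega}
\Omega_b=(\text{unit})\cdot z_0^{d_0}\cdots z_k^{d_k}\,d\log z_1\wedge\dots\wedge d\log z_k\wedge dz_{k+1}\wedge\dots\wedge dz_n .
\end{equation}
Put $\Vol(b)=\int_{Y_b}|\Omega_b|^2$ and $\mu_b=|\Omega_b|^2/\Vol(b)$. We call $b$ \emph{admissible} if $m=n$, or if $\max_i|a_i-a_i^*|\leq3/s$. The next lemma keeps track of the errors in the computation of \cite{BJ}.

\begin{lem}\label{lem:volume}
There is a smooth function $\upsilon(a)$, pluriharmonic if $m=n$, with
\begin{equation}\label{eqn:Vol}
\log\Vol(b)=m\log s+\upsilon(a)+O(1/s).
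\end{equation}
For some $\beta>0$ we have $\int e^{\beta s\dist(\Log,Sk(X))}d\mu_b\leq C$. If $b$ is admissible, then for every Lipschitz function $f$ on $\Delta$,
\begin{equation}\label{eqn:W1}
\Big|\int f\circ\Log\,d\mu_b-\int f\,d\mu_0\Big|\leq C\operatorname{Lip}(f)/s .
\end{equation}
\end{lem}

\begin{proof}
We may assume $|f|\leq C$ and $\operatorname{Lip}(f)\leq1$. We integrate $f\circ\Log\,|\Omega_b|^2$ using a smooth partition of unity on $\mathcal{Y}$ and logarithmic polar coordinates. In a chart let $J=\{i\leq k:d_i=0\}$. The density decays exponentially in the variables $-\log|z_i|$ with $i\leq k$, $i\notin J$, and their sum controls $s\dist(\Log,Sk(X))$. So the chart contributes $O(s^{m-1})$ unless $|J|=m+1$.

If $|J|=m+1$, we set $z_i=0$ for $i\in J$ in the smooth factor of the density. The relative error is $O(\sum_J|z_i|)$, which integrates to $O(s^{m-1})$. Projecting $\Log$ to $\Delta_J$ also costs $O(s^{m-1})$, by the exponential decay. Hence
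\[
\int f\circ\Log\,|\Omega_b|^2=s^m\sum_JW_J(a)\int_{\Delta_J}f\,dx+O(s^{m-1}).
\]
Here $\Delta_J$ runs over the $m$-faces of $Sk(X)$, and $W_J(a)$ is a fixed multiple of the squared $L^2$-norm of the residue of $\Omega$ on $E_J$. It is smooth and positive. The same computation gives the exponential moment.

For $m<n$ this proves the lemma, since $\mu_0$ has weights proportional to $W_J(a^*)$. For $m=n$, each $W_J$ is the squared modulus of a holomorphic function. It is independent of $J$ by \cite[Thm. C]{BJ}, applied to the families with $a$ constant. The remaining claims follow.
\end{proof}

\subsection{Energy and relative volume}\label{sect:energy}

For a continuous $\omega$-psh function $u$ on $Y_b$ we write $\omega_u=\omega+dd^cu$, $\MA(u)=\omega_u^n/V$, and
\[
\E_b(u)=\frac{1}{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j}.
\]
On $X_t$ we write $\E_t$. If $u$ is only continuous, its $\omega$-psh envelope $Pu$ is continuous. Fix a smooth volume form on $Y_b$, and let $\operatorname{Gram}_l(u)$ be the determinant of the $L^2$ product on $H^0(Y_b,lL)$ with weight $e^{-2lu}$. By \cite[Thm. A]{BB},
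\begin{equation}\label{eqn:BB}
\E_b(Pu)=\lim_{l\to\infty}\frac{1}{2l\,h^0(lL)}\log\frac{\operatorname{Gram}_l(0)}{\operatorname{Gram}_l(u)} .
\end{equation}

Let $\E_0$ be the NA energy, defined by the same formula as $\E_b$ with the model metric as reference. We use the following facts from \cite{BFJ1}. NA psh potentials are Lipschitz on $\Delta$, and can only increase under the retraction to $\Delta$. For $f\in C^0(\Delta)$, the largest psh potential $Pf$ with $Pf\leq f$ on $\Delta$ is continuous. The sup norm defined by $Pf$ on $H^0(X_K,lL)$ is therefore
\[
\norm{\sigma}_{lf}=\max_{x\in\Delta}e^{-val_x(\sigma)-lf(x)} .
\]
By \cite[Thm. A]{BE},
\begin{equation}\label{eqn:BE}
\E_0(Pf)=\lim_{l\to\infty}\frac{1}{l\,h^0(lL)}\log\frac{\det\norm{\cdot}_0}{\det\norm{\cdot}_{lf}} .
\end{equation}
Finally, $\phi_0$ minimises $\int\varphi\,d\mu_0-\E_0(\varphi)$ among continuous psh potentials \cite{BFJ2}. Hence
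\begin{equation}\label{eqn:NAmin}
\int f\,d\mu_0-\E_0(Pf)\geq-\E_0(\phi_0),\qquad\forall f\in C^0(\Delta).
\end{equation}

\section{Tropical profile of a K\"ahler potential}\label{sect:profile}

The estimates of this section refine those of \cite{LiSkoda}. We need errors of size $O(1)$ rather than $O(s)$, up to the boundary of every face.

\subsection{A doubling inequality}

The next lemma adapts the classical length-area argument for multivalent functions; compare the Bernstein inequalities of \cite{RY}.

\begin{lem}\label{lem:doubling}
Let $u$ be $\omega$-psh on $Y_b$. Let $\{q+\lambda\xi:|\lambda|\leq3\}$ be a disc in a chart of $Y_b$, affine in the coordinates $z_1,\dots,z_n$. Then
$\sup_{|\lambda|\leq2}u\leq\sup_{|\lambda|\leq1}u+C$.
\end{lem}

\begin{proof}
By decreasing approximation we may assume that $u$ is smooth. The disc is cut out by $n-1$ linear combinations of $G,G_1,\dots,G_n$. By B\'ezout it lies on an irreducible projective curve of degree at most $A^{n-1}V$. Let $\Gamma$ be the normalisation of this curve. Let $u_1\leq u_2$ be the two suprema, and put $w=\min(\max(u,u_1),u_2)-u_1$. Then
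\[
\int_\Gamma dw\wedge d^cw=-\int_\Gamma w\,dd^cu\leq\int_\Gamma w\,\omega\leq C(u_2-u_1).
\]
Since $w$ vanishes on the unit disc, the Poincar\'e inequality bounds its squared $W^{1,2}$-norm on $\{|\lambda|<3\}$ by $C(u_2-u_1)$.

On the other hand $u+\phi_h$ is subharmonic. So each circle $|\lambda|=\text{const}\in[2,3]$ contains a point where $w\geq u_2-u_1-C$. We apply the embedding $W^{1,2}\subset C^0$ on these circles and integrate over the radius. This gives $(u_2-u_1-C)_+^2\leq C(u_2-u_1)$.
\end{proof}

\subsection{The profile}

Let $B(q)$ be the $g_b$-ball around $q$ of a small fixed radius $r_0$.

\begin{prop}\label{prop:profile}
There are constants $C_0\geq\operatorname{Lip}(\phi_0|_\Delta)$ and $\beta>0$ with the following property. For an $\omega$-psh function $u$ on $Y_b$, define its \emph{profile}
\[
u^\sharp(x)=\sup_{q\in Y_b}\big(u(q)/s-C_0|\Log q-x|\big),\qquad x\in\Delta .
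\]
Then $u^\sharp$ is $C_0$-Lipschitz, $u\leq s\,u^\sharp\circ\Log$, and for every $q$,
\begin{equation}\label{eqn:localSkoda}
\fint_{B(q)}e^{\beta(s\,u^\sharp\circ\Log-u)}\,dvol_{g_b}\leq C .
\end{equation}
\end{prop}

\begin{proof}
Only (\ref{eqn:localSkoda}) needs proof. We first claim that
\begin{equation}\label{eqn:distance}
d_{g_b}(q,q')\leq C(1+s|\Log q-\Log q'|).
\end{equation}
Within one chart this is clear in logarithmic polar coordinates. Now let $x$ lie in the interior of $\Delta_J$. The charts whose face contains $x$ cover the connected stratum $E_J$. If two of them meet on $E_J$, they share a fixed neighbourhood of a general point of $E_J$, and this neighbourhood contains points of $Y_b$ with $\Log=x+O(1/s)$. So all points of these charts with $\Log=x+O(1/s)$ lie at bounded distance from each other. Finally, any $x,x'\in\Delta$ are joined by boundedly many segments inside faces, of total length at most $C|x-x'|$. This proves (\ref{eqn:distance}).

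Let $u^*(q)=\sup_{B(q)}u$. Small $g_b$-balls around $q$ are comparable to Euclidean balls in the coordinates $z_i/|z_i(q)|$ ($1\leq i\leq k$) and $z_i$ ($i>k$). We apply Lemma \ref{lem:doubling} a bounded number of times on the lines through $q$. It shows that multiplying or dividing the radius by a fixed factor changes $u^*(q)$ by $O(1)$. In particular $|u^*(q)-u^*(q')|\leq C$ when $d_{g_b}(q,q')\leq r_0$. By (\ref{eqn:distance}), for a suitable $C_0$,
\[
|u^*(q)-u^*(q')|\leq C_0(1+s|\Log q-\Log q'|).
\]
Hence $s\,u^\sharp(\Log q)\leq u^*(q)+C_0$. The psh function $u+\phi_h-s\,u^\sharp(\Log q)$ is thus at most $C$ on the double of $B(q)$, and its supremum on $B(q)$ is at least $-C$. The local H\"ormander-Skoda estimate gives (\ref{eqn:localSkoda}).
\end{proof}

By (\ref{eqn:Omega}), the density of $\mu_b$ with respect to $dvol_{g_b}$ varies by a bounded factor on each $B(q)$. So we can sum (\ref{eqn:localSkoda}) over a covering of bounded multiplicity. Combined with Lemma \ref{lem:volume}, this shows that the non-negative function
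\[
\Xi_u=(s\,u^\sharp\circ\Log-u)+s\dist(\Log,Sk(X))
\]
satisfies, after decreasing $\beta$,
\begin{equation}\label{eqn:tail}
\mu_b(\Xi_u>\lambda)\leq Ce^{-\beta\lambda}.
\end{equation}
In particular, for admissible $b$,
\begin{equation}\label{eqn:mean}
\int u\,d\mu_b=s\int u^\sharp d\mu_0+O(1).
\end{equation}
Since profiles are Lipschitz, any two $\omega$-psh functions satisfy
\begin{equation}\label{eqn:two}
u-u'\leq s\max_{Sk(X)}\big(u^\sharp-(u')^\sharp\big)+C\,\Xi_{u'} .
\end{equation}

\subsection{Domination}

We use Ko\l odziej's estimate \cite{Kol} in the form of \cite[Thm. 2.7]{LiFermat}. Let $\theta$ be a K\"ahler form, and let $\mu$ be the normalised volume measure of a K\"ahler form $\theta+dd^c\varphi$. Suppose that $\int e^{-v}d\mu\leq C'$ for all $\theta$-psh $v$ with $\sup v=0$. Then there is $B=B(n,C')$ such that $\osc\varphi\leq B$, and
\begin{equation}\label{eqn:Kol}
\min\varphi\geq-\lambda-B\,\mu(\varphi\leq-\lambda)^{1/2n}\quad\text{whenever}\quad\mu(\varphi\leq-\lambda)\leq B^{-2n}.
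\end{equation}

\begin{cor}\label{cor:domination}
Let $\phi_b$ be a CY potential on $Y_b$. Then $\osc\phi_b\leq Cs$. If $u$ is smooth with $\omega_u>0$ and $\osc u\leq Cs$, then
\[
\sup_{Y_b}(u-\phi_b)\leq s\max_{Sk(X)}(u^\sharp-\phi_b^\sharp)+C\log s .
\]
\end{cor}

\begin{proof}
An $\omega$-psh function with supremum zero has bounded profile. So (\ref{eqn:tail}) verifies the hypothesis for $\theta=\omega/s$, and hence for $\theta=\omega_u/s$. The first choice gives $\osc\phi_b\leq Cs$. By (\ref{eqn:tail}) and (\ref{eqn:two}), the asserted bound on $u-\phi_b$ holds outside a set of measure $s^{-2n}$. Now apply (\ref{eqn:Kol}) to $\varphi=(\phi_b-u)/s$.
\end{proof}

\section{The determinant}\label{sect:det}

\subsection{Determinant and energy}

The central fibre is reduced of degree $V$. After a general linear change of coordinates, made before choosing charts and spreading out, the projection $[Z_0:\dots:Z_n]$ is finite on $\mathcal{X}_0$. Moreover, over some ball in $\{Z_0\neq0\}\subset\mathbb{P}^n$ it has $V$ disjoint smooth sheets, separated by $Z_{n+1}/Z_0$. The same then holds uniformly for all $Y_b$.

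For large $l$, let $\sigma_1,\dots,\sigma_N$ be the monomials of degree $l$ in $Z_0,\dots,Z_{n+1}$ which have degree less than $V$ in $Z_{n+1}$. Then $N=h^0(lL)+O(l^{n-1})$. On every fibre, including $\mathcal{X}_0$,
\begin{equation}\label{eqn:coeff}
\max_i|c_i|\leq C^l\sup\Big|\sum c_i\sigma_i\Big|_h,\qquad c_i\in\C .
\end{equation}
To see this, write the section as $\sum_{j<V}Z_{n+1}^jP_j(Z_0,\dots,Z_n)$. Inverting a Vandermonde matrix of size $V$ bounds each $P_j$ on the ball, and hence bounds its coefficients.

On the $N$-fold fibre product we define
\[
D(q_1,\dots,q_N)=\det(\sigma_i(q_\nu)),\qquad\norm{D}_u=\sup_{Y_b^N}|D|_h\,e^{-l\sum u(q_\nu)} .
\]

\begin{lem}\label{lem:complexlimit}
We have $|\log\norm{D}_0|\leq ClN$. For fixed $b$ and $u\in C^0(Y_b)$,
\[
\E_b(Pu)=\lim_{l\to\infty}\frac{1}{lN}\log\frac{\norm{D}_0}{\norm{D}_u}.
\]
\end{lem}

\begin{proof}
Clearly $\norm{D}_0\leq N!\leq e^{ClN}$. For the lower bound, let $D_j$ be the leading $j\times j$ minor. As a function of $q_j$ it is a combination of the $\sigma_i$, in which $\sigma_j$ has coefficient $D_{j-1}$. By (\ref{eqn:coeff}) we can choose the points successively so that $|D_j|_h\geq C^{-l}|D_{j-1}|_h$.

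The relative eigenvalues of the two $L^2$ products in (\ref{eqn:BB}) are $e^{O(l)}$. By interlacing, restriction to the span of the $\sigma_i$ changes the logarithm in (\ref{eqn:BB}) by $O(l^n)=o(lN)$. The squared $L^2$-norm of $D$ is $N!$ times the restricted Gram determinant. It agrees with $\norm{D}_u^2$ up to a factor $e^{o(lN)}$, by the Bernstein-Markov inequality in each variable, as in \cite{BB}.
\end{proof}

Let $\x=(x_1,\dots,x_N)\in\Delta^N$, and choose for each $\nu$ a chart whose face contains $x_\nu$. A \emph{monomial} is an expression $\m=t^j\prod_\nu z_\nu^{\alpha_\nu}$ with all $\alpha_\nu$ reduced. We put $|\alpha|=\sum|\alpha_\nu|$ and $\deg\m=j+|\alpha|$.

A \emph{weight} assigns non-negative real numbers to $t$ and to all $z_{\nu,i}$, compatibly with the relations $t=z_{\nu,0}\cdots z_{\nu,k}$. It extends additively to monomials. It is \emph{generic} if these numbers are positive and distinct monomials have distinct weights. We regard $\x$ as the weight with $\x(t)=1$ and $\x(z_{\nu,i})=x_{\nu,i}$, where $x_{\nu,i}=0$ for $i>k$.

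Let $v(\x)$ be the least $\x$-weight of a monomial occurring in the expansion of $D$ \emph{for the original family $\mathcal{X}$}. If we expand only in the points other than $q_\nu$, the coefficients are sections of $lL$ over $K$. So (\ref{eqn:val}) shows that $v(\x)$ does not depend on the charts. For $f\in C^0(\Delta)$ put
\[
\mathcal{D}_l(f)=\sup_{\x\in\Delta^N}\Big(-v(\x)-l\sum f(x_\nu)\Big).
\]
The following is a version of the NA transfinite diameter formula of \cite{BE}.

\begin{lem}\label{lem:NAlimit}
The supremum is attained, $\mathcal{D}_l(0)=0$, and $\mathcal{D}_l(f)/lN\to-\E_0(Pf)$.
\end{lem}

\begin{proof}
We claim that $\mathcal{D}_l(f)=\log\norm{\sigma_1\wedge\dots\wedge\sigma_N}_{lf}$. Both sides transform in the same way under $GL(N,K)$, so we may assume that the $\sigma_i$ are orthogonal for $\norm{\cdot}_{lf}$. The inequality $\leq$ is then the ultrametric inequality. For the converse we choose the $x_j$ successively. Given $x_1,\dots,x_{j-1}$, take a term of least weight in $D_{j-1}$, with coefficient $c\in K$. The coefficient of the same term in $D_j$ is a section $c\sigma_j+\sum_{i<j}c_i\sigma_i$. Its norm is at least $|c|\norm{\sigma_j}_{lf}$, and we let $x_j$ attain this norm. This proves the claim and the attainment.

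By (\ref{eqn:coeff}) the monomials $\sigma_i$ are linearly independent on the reduced fibre $\mathcal{X}_0$, so they are orthonormal for $\norm{\cdot}_0$. Determinants of ultrametric norms are multiplicative in short exact sequences. Passing to the span of the $\sigma_i$ therefore changes the logarithm in (\ref{eqn:BE}) by $O(l^n)$, and the limit follows.
\end{proof}

\subsection{Upper bound}

\begin{lem}\label{lem:upper}
There is a constant $s_1$ with the following property. For all $q_1,\dots,q_N\in X_t$ there is $\x\in\Delta^N$ with $|x_\nu-\Log q_\nu|\leq C/s$ and
\[
\log|D|_h(q_1,\dots,q_N)\leq-(s-s_1)v(\x)+ClN .
\]
\end{lem}

\begin{proof}
Let $s_1$ be the largest value of $|\log r^{k+1}|$ among the charts. Place $q_\nu$ in a chart with $|z_{\nu,i}|<r$, and define $x_\nu$ by $|z_{\nu,i}|=r(|t|/r^{k+1})^{x_{\nu,i}}$ for $i\leq k$. Move the points by $z_{\nu,i}\mapsto e^{-\lambda x_{\nu,i}}z_{\nu,i}$. They remain in a common fibre of $\mathcal{X}$, and for $\operatorname{Re}\lambda\geq-(s-s_1)$ they remain in $\{|z_i|\leq r\}$. On this half plane $|D(\lambda)|\leq e^{ClN}$. The Taylor expansion shows that $e^{v(\x)\lambda}D(\lambda)$ is bounded there, so the maximum principle gives the estimate at $\lambda=0$.
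\end{proof}

\subsection{Arithmetic lower bound}

We first bound the exponents of a leading monomial.

\begin{lem}\label{lem:exponent}
For every $\x$, the expansion of $D$ for $\mathcal{X}$ contains a monomial of $\x$-weight $v(\x)$ with $|\alpha|\leq ClN$.
\end{lem}

\begin{proof}
Let $\x'$ be a generic weight with $\x'(t)=1$, and let $\m$ be the monomial of $D$ of least $\x'$-weight. As $t\to0$, the ratio $D/\m$ tends to a non-zero constant, uniformly where each $|z_{\nu,i}|$ is within a fixed factor of $|t|^{\x'(z_{\nu,i})}$. Fix $\nu$ and $i\geq1$, and multiply $z_{\nu,i}$ by $1+\lambda/4$ inside $X_t$. This multiplies $\m$ by $(1+\lambda/4)^e$, where $e=\alpha_{\nu,i}-\alpha_{\nu,0}$ if $i\leq k$, and $e=\alpha_{\nu,i}$ otherwise. Lemma \ref{lem:doubling}, applied to $l^{-1}\log|D|_h$ as a function of $q_\nu$, gives $|e|\leq Cl$. As $\alpha_\nu$ is reduced, $|\alpha_\nu|\leq Cl$.

Now let $\x'\to\x$. The weight of $\m$ stays bounded, so only finitely many monomials $\m$ arise. One that arises infinitely often has least $\x$-weight.
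\end{proof}

For the family $\mathcal{Y}$ we expand $D=\sum c_\m(a)\,\m$. For $0<\rho<1$ we consider tori
\[
\T=\{|t|=e^{-s},\ |a_i-a_i'|=\rho\}\subset S,\qquad\text{and put}\quad\Lambda=1+|\log\rho| .
\]
The next lemma combines Eisenstein's theorem on algebraic power series with Liouville's argument. We shrink $S$ once more in its proof.

\begin{lem}\label{lem:Liouville}
There is a constant $C_1$ such that $\fint_\T\log|c_\m|\geq-C_1\Lambda(\deg\m+lN)$ whenever $c_\m\not\equiv0$.
\end{lem}

\begin{proof}
In each chart, $(z,a)$ are \'etale coordinates on the $\Q$-variety $\mathcal{Y}$. Near the centre, $\mathcal{Y}$ is therefore given by polynomial equations $F(z,a,y)=0$ over $\Q$, with $\partial F/\partial y$ invertible. We may include the functions $Z_i/Z_{i_0}$ among the variables $y$. Put $\eta=y-y(0,a)$, and multiply the equations by the inverse Jacobian at $z=0$. They become
\[
\eta=\Phi(z,\eta),
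\]
where $\Phi$ is a polynomial map, each of whose terms involves $z$ or is at least quadratic in $\eta$. Let $\gamma=(\gamma_1,\gamma_2,\dots)$ be the finite list of all coefficients of $\Phi$ and all components of $y(0,a)$, for all charts. The $\gamma_i$ are holomorphic near $a^*$ and algebraic over $\Q(a)$. We shrink $S$ so that they are holomorphic on it.

Say that a function has \emph{size at most $H$} if it is an integer polynomial in $\gamma$ of degree at most $H$, whose coefficients have total modulus at most $e^H$. Solve for $\eta$ recursively, treating the $\gamma_i$ as indeterminates. The coefficient of $z^\alpha$ is a polynomial with non-negative integer coefficients, of degree at most $2|\alpha|-1$ by induction. The sum of its coefficients is its value at $\gamma=(1,\dots,1)$, which is at most $C^{|\alpha|}$ by the holomorphic implicit function theorem. So the coefficient of $z^\alpha$ in $Z_i/Z_{i_0}$ has size at most $C(|\alpha|+1)$.

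Now $c_\m$ is a signed sum of products of $lN$ such coefficients, of total order at most $(n+1)\deg\m$. The number of products is at most $N!\,2^{(n+1)(\deg\m+lN)}$. Hence $c_\m$ has size at most $H$, for some integer $H\leq C(\deg\m+lN)$.

Fix a non-zero $Q_0\in\Z[a]$ such that all $Q_0\gamma_i$ are integral over $\Z[a]$. Then $Q_0^Hc_\m$ is integral over $\Z[a]$. Its norm from $\Q(a,\gamma)$ to $\Q(a)$ is therefore a non-zero polynomial $Q\in\Z[a]$. The conjugates of $Q_0\gamma_i$ are bounded by $C(1+|a|)^C$ on $\C^p$, so those of $Q_0^Hc_\m$ are bounded by $e^{CH}(1+|a|)^{CH}$. It follows that $\deg Q\leq CH$, and that $|Q|\leq e^{CH}|c_\m|$ on $S$.

The lexicographically leading coefficient of $Q$ is a non-zero integer, and it is unchanged by translating $a$. Jensen's formula in each variable gives $\fint_\T\log|Q|\geq\deg Q\cdot\log\rho$, which proves the lemma.
\end{proof}

Let $T_b(\x)\subset Y_b^N$ be the real torus $\{|z_{\nu,i}|=r(|t|/r^{k+1})^{x_{\nu,i}}\text{ for all }\nu,i\}$. On it $\Log q_\nu=x_\nu+O(1/s)$.

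\begin{prop}\label{prop:lower}
For every $\x\in\Delta^N$,
\[
\fint_{b\in\T}\fint_{T_b(\x)}\log|D|_h\geq-s\,v(\x)-C\Lambda\,(v(\x)+lN).
\]
\end{prop}

\begin{proof}
We may use the local trivialisations instead of $h$, at the cost of $ClN$. Let $\y$ be the weight given by $-\log|\cdot|$ on these tori, so that $\y(\m)\leq s\,\x(\m)+C|\alpha|$. For fixed $a$, let $\mathcal{R}_a(\y)$ be the mean of $\log|D|$ over $\arg t$ and $T_b(\x)$. This is the Ronkin function of $D$ (compare \cite{PR}). It is defined and convex on the convex set of weights for which the torus lies in the charts.

Choose a generic weight $\y'$ such that, on all monomials,
\[
\y+C_1\Lambda\deg\leq\y'\leq\y+C\Lambda\deg .
\]
Let $\m$ have the least $\y'$-weight among the monomials with $c_\m\not\equiv0$. If $c_\m(a)\neq0$, the function
\[
\lambda\mapsto\mathcal{R}_a(\y+\lambda\y')+(\y+\lambda\y')(\m)
\]
is convex on $[0,\infty)$ and tends to $\log|c_\m(a)|$. It is therefore non-increasing, and $\mathcal{R}_a(\y)\geq\log|c_\m(a)|-\y(\m)$. By Lemma \ref{lem:Liouville},
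\[
\fint_\T\mathcal{R}_a(\y)\geq-\y'(\m)-C_1\Lambda lN .
\]

Let $t^jz^\alpha$ be the monomial of Lemma \ref{lem:exponent}; note that $j\leq v(\x)$. It occurs after substituting $a=a(t)$, so the coefficient of $t^{j'}z^\alpha$ is not identically zero for some $j'\leq j$. Hence
\[
\y'(\m)\leq\y'(t^jz^\alpha)\leq s\,v(\x)+C\Lambda\,(v(\x)+lN).\qedhere
\]
\end{proof}

\section{Energy convergence}\label{sect:energyconv}

For $b\in S$ with $t\neq0$, let $\phi_b$ be a CY potential on $Y_b$, and put
\[
\F(b)=\int\phi_b\,d\mu_b-\E_b(\phi_b).
\]
This does not depend on the normalisation of $\phi_b$, and $|\F|\leq Cs$. On the original family $\F=-\E_t(\phi_t)$.

\subsection{Consequences of the determinant bounds}

\begin{prop}\label{prop:test}
We have $\E_t(s\phi_{0,t})\geq s\,\E_0(\phi_0)-C$.
\end{prop}

\begin{proof}
Let $f=\phi_0|_\Delta$ and $u=s\,f\circ\Log$, so that $Pu=s\phi_{0,t}$. Since $f$ is Lipschitz, Lemma \ref{lem:upper} gives $\log\norm{D}_u\leq(s-s_1)\mathcal{D}_l(f)+ClN$. Lemmas \ref{lem:complexlimit} and \ref{lem:NAlimit} yield $\E_t(Pu)\geq(s-s_1)\E_0(Pf)-C$. Finally $Pf\geq\phi_0$.
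\end{proof}

\begin{prop}\label{prop:average}
If $\T$ consists of admissible points, then $\fint_\T\F\geq-s\,\E_0(\phi_0)-C\Lambda$.
\end{prop}

\begin{proof}
Normalise $\sup\phi_b=0$, and let $f=\fint_\T\phi_b^\sharp$ be the averaged profile. It is Lipschitz and $|f|\leq C$. Let $\x$ attain $\mathcal{D}_l(f)$. As $\mathcal{D}_l(0)=0$, we have $v(\x)\leq ClN$. For each $b\in\T$,
\[
\log\norm{D}_{\phi_b}\geq\fint_{T_b(\x)}\log|D|_h-ls\sum_\nu\phi_b^\sharp(x_\nu)-ClN .
\]
Averaging over $b$ and using Proposition \ref{prop:lower}, we get
\[
\fint_\T\log\norm{D}_{\phi_b}\geq s\,\mathcal{D}_l(f)-C\Lambda lN .
\]
We divide by $lN$ and let $l\to\infty$. The sequence in Lemma \ref{lem:complexlimit} is bounded by $\sup|\phi_b|$, so dominated convergence applies and gives
\[
\fint_\T\E_b(\phi_b)\leq s\,\E_0(Pf)+C\Lambda .
\]
By (\ref{eqn:mean}), the average of $\int\phi_b\,d\mu_b$ is $s\int f\,d\mu_0+O(1)$. We conclude by (\ref{eqn:NAmin}).
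\end{proof}

\subsection{Removing the average}

Let $\pi:\mathcal{Y}\to S$ be the projection. The form $\frac{1}{(n+1)V}\pi_*\omega^{n+1}$ is proportional to the curvature of the Deligne self-pairing of $(\mathcal{O}(1),h)$. The metric on this pairing is continuous for any flat projective family \cite{Mor}. So on $\{t\neq0\}$ this form equals $dd^c\varrho$ for a bounded function $\varrho$.

\begin{lem}\label{lem:super}
On $S\cap\{t\neq0\}$ we have $dd^c\log\Vol\leq0$ and
\[
dd^c(\F-\varrho)\leq-\osc(\phi_b)\,dd^c\log\Vol .
\]
\end{lem}

\begin{proof}
Restrict to a complex line with coordinate $\tau$. The $\phi_b$ can be normalised to form a smooth function $\phi$ on the total space. Write $\Theta=\omega+dd^c\phi$, locally $\Theta=\sqrt{-1}\partial\bar\partial\Psi$. Let $\xi$ be the lift of $\partial_\tau$ which is $\Theta$-orthogonal to the fibres, and let
\[
c=\Psi_{\tau\bar\tau}-\Psi^{\bar ji}\Psi_{\tau\bar j}\Psi_{i\bar\tau}
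\]
be the geodesic curvature. Put $\Box=\Psi^{\bar ji}\partial_i\partial_{\bar j}$ and $\kappa=-\partial_\tau\partial_{\bar\tau}\log\Vol$.

We recall Schumacher's formula \cite{Sch}, in its CY form \cite{BCS}. At a given point choose coordinates with $\Psi_{i\bar j}=\delta_{ij}$ and $\Psi_{\tau\bar j}=0$. Then
\[
\Box c=\partial_\tau\partial_{\bar\tau}\log\det(\Psi_{i\bar j})-\sum_{i,j}|\Psi_{\tau\bar i\bar j}|^2\leq\kappa,
\]
because $\Vol\cdot\det(\Psi_{i\bar j})$ is the squared modulus of a holomorphic function. Integrating over the fibre gives $\kappa\geq0$.

Since $\Theta$ and $\omega$ are closed,
\[
dd^c\!\int\phi\,d\mu_b=\frac1V\pi_*\big((\Theta-\omega)\wedge\Theta^n\big),\qquad dd^c\E_b(\phi)=\frac{\pi_*(\Theta^{n+1}-\omega^{n+1})}{(n+1)V}.
\]
Let $\operatorname{tr}\omega=n-\Box\phi/\pi$ be the fibrewise trace with respect to $\Theta$. Then
\begin{align*}
dd^c(\F-\varrho)&=\frac1V\pi_*\Big(\frac{n}{n+1}\Theta^{n+1}-\omega\wedge\Theta^n\Big)\\
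&=\Big(\int\big(c\,(n-\operatorname{tr}\omega)-|\xi|_\omega^2\big)\,d\mu_b\Big)\sqrt{-1}\,d\tau\wedge d\bar\tau .
\end{align*}
We discard $|\xi|_\omega^2\geq0$, and conclude from
\[
\int c\,\Box\phi\,d\mu_b=\int(\phi_b-\min\phi_b)\,\Box c\,d\mu_b\leq\kappa\osc\phi_b .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:pointwise}
We have $\E_t(\phi_t)\leq s\,\E_0(\phi_0)+Cs\epsilon$.
\end{prop}

\begin{proof}
Fix $t$, and put $b_0=(t,a(t))$ and $\ell=2\log s$. Take $\rho=1/s$ if $m<n$, and a small constant $\rho$ if $m=n$. In both cases $\Lambda\leq Cs\epsilon$. Let $\T_\pm$ be the tori of radius $\rho$ and centre $a'=a(t)$ at the levels $s\pm\ell$. They consist of admissible points. Let $\nu$ be the average of their Haar probability measures.

By Corollary \ref{cor:domination} and Lemma \ref{lem:super}, for a large constant $C_2$ the function
\[
\mathcal{G}=\F-\varrho+C_2s\log\Vol\qquad(s\text{ fixed})
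\]
is plurisuperharmonic between the levels $s-\ell$ and $s+\ell$. It is $O(s\log s)$ there. We apply the mean value inequality first in $a$, and then on the annulus in $t$. Seen from $t$, the harmonic measure has density $\sum_{j\in\Z}e^{\sqrt{-1}j\theta}/\cosh(j\ell)=1+O(s^{-2})$ with respect to $d\theta/4\pi$ on each boundary circle. Hence $\mathcal{G}(b_0)\geq\int\mathcal{G}\,d\nu-C$.

By (\ref{eqn:Vol}),
\[
\int\log\Vol\,d\nu-\log\Vol(b_0)=\frac m2\log\Big(1-\frac{\ell^2}{s^2}\Big)+\int\upsilon\,d\nu-\upsilon(a(t))+O(1/s).
\]
This is $O(1/s)$, since either $\rho=1/s$ or $\upsilon$ is pluriharmonic. Therefore $\F(b_0)\geq\int\F\,d\nu-C$. Proposition \ref{prop:average}, applied to $\T_+$ and $\T_-$, bounds the last integral from below by $-s\,\E_0(\phi_0)-C\Lambda$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:energy}}

By Richberg approximation, choose a smooth function $\psi$ on $X_t$ with $\omega_\psi>0$ and $s\phi_{0,t}-1\leq\psi\leq s\phi_{0,t}$. Then $|\psi|\leq Cs$. Put
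\[
w=\psi-\phi_t,\qquad\Sigma=\sum_{j=0}^{n-1}\omega_\psi^j\wedge\omega_{CY,t}^{n-1-j},\qquad\mathcal{I}=\frac1V\int dw\wedge d^cw\wedge\Sigma .
\]
Integration by parts gives the standard inequality
\[
0\leq\frac{\mathcal{I}}{n+1}\leq\int w\,d\mu_t-\E_t(\psi)+\E_t(\phi_t).
\]
By (\ref{eqn:W1}) and Propositions \ref{prop:test} and \ref{prop:pointwise}, each of the three quantities
\[
\int w\,d\mu_t,\qquad s\,\E_0(\phi_0)-\E_t(\psi),\qquad\E_t(\phi_t)-s\,\E_0(\phi_0)
\]
is at most $Cs\epsilon$. Their sum is non-negative, so each is $O(s\epsilon)$. This proves Theorem \ref{thm:energy}. We have also shown
\begin{equation}\label{eqn:key}
\mathcal{I}\leq Cs\epsilon,\qquad\Big|\int w\,d\mu_t\Big|\leq Cs\epsilon,\qquad\int(s\,\phi_0\circ\Log-\psi)\,d\mu_t\leq Cs\epsilon .
\end{equation}

\section{Potential convergence}\label{sect:potential}

We keep the notation $\psi$, $w$, $\Sigma$, $\mathcal{I}$.

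\subsection{Estimate on the essential skeleton}

\begin{prop}\label{prop:skeleton}
On $Sk(X)$, the functions $\phi_t^\sharp$, $\psi^\sharp$ and $\phi_0$ agree up to $C\epsilon^{1/(m+1)}$.
\end{prop}

\begin{proof}
The function $\phi_0-\psi^\sharp$ is non-negative and uniformly Lipschitz. Its $\mu_0$-mean is $O(\epsilon)$ by (\ref{eqn:mean}) and (\ref{eqn:key}). As $Sk(X)$ has pure dimension $m$, it is $O(\epsilon^{1/(m+1)})$ on $Sk(X)$. The mean of $\psi^\sharp-\phi_t^\sharp$ is also $O(\epsilon)$. Since $Sk(X)$ is connected, it remains to bound the oscillation of $\psi^\sharp-\phi_t^\sharp$ on each $m$-face $\Delta_J$.

Take a chart with face $\Delta_J$. Put $y_i=-\log|z_i|$, and
\[
U=\{y\in\R^{m+1}:\ \textstyle\sum y_i=s,\ y_i\geq|\log r|\}.
\]
We use $y_1,\dots,y_m$ as coordinates on $U$. Let $\bar u(y)$ be the mean of a function $u$ over $\{|z_i|=e^{-y_i}\ (i\leq m),\ |z_i|<r\ (i>m)\}$. If $u$ is $\omega$-psh, then $\overline{u+\phi_h}$ is convex on a neighbourhood of $U$ of fixed size. By Proposition \ref{prop:profile} it agrees with $s\,u^\sharp(y/s)$ up to $O(1)$ in $L^1$ on balls of fixed radius, and hence pointwise by convexity. In particular it is uniformly Lipschitz on $U$.

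Let $U_R\subset U$ be a homothetic copy of $U$ of diameter $R$. The mean of $|\partial/\partial y_i|^2_{\omega_{CY,t}}$ is a fixed multiple of $\partial_{y_i}^2\overline{\phi_t+\phi_h}$. By the Lipschitz bound, its integral over $U_R$ is at most $CR^{m-1}$. In this chart $\mu_t$ is comparable to $s^{-m}$ times the $g_b$-volume. So Cauchy-Schwarz and (\ref{eqn:key}) give
\[
\int_{U_R}|\nabla\bar w|\,dy\leq C(s^m\mathcal{I})^{1/2}R^{(m-1)/2}\leq C(s^{m+1}\epsilon\,R^{m-1})^{1/2}.
\]
If $m=1$, this bounds $\osc_U\bar w$ by $Cs\epsilon^{1/2}$.

If $m\geq2$, fix $y\in U$, and take the copies $U_R$ with centre of homothety $y$. By the Poincar\'e inequality, the means of $\bar w$ over $U_R$ and $U_{R/2}$ differ by at most $C(s^{m+1}\epsilon\,R^{1-m})^{1/2}$. The sum over dyadic scales $R\geq R_0:=s\epsilon^{1/(m+1)}$ is at most $CR_0$. On $U_{R_0}$ the oscillation of $\bar w$ is at most $CR_0$, because profiles are Lipschitz. Hence $\osc_U\bar w\leq CR_0$.

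Finally $\bar w(y)=s(\psi^\sharp-\phi_t^\sharp)(y/s)+O(1)$, and $U/s$ is $O(1/s)$-dense in $\Delta_J$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:main}}

\emph{Part (ii).} By Proposition \ref{prop:skeleton},
\[
|\phi_t-s\,\phi_0\circ\Log|\leq Cs\epsilon^{1/(m+1)}+C\,\Xi_{\phi_t}.
\]
By (\ref{eqn:tail}), $\Xi_{\phi_t}\leq C\sqrt s\leq Cs\epsilon^{1/(m+1)}$ outside a set of measure $e^{-\sqrt s}$.

\medskip
\emph{Part (iii).} The diameter of $\omega_{CY,t}$ is at most $C\sqrt s$ by Li-Tosatti \cite{LT}. The first eigenvalue of a compact Ricci-flat manifold is at least $\pi^2/\operatorname{diam}^2$ \cite{ZY}. So (\ref{eqn:key}) gives $\int w^2d\mu_t\leq Cs^2\epsilon$. The function $s\,\phi_0\circ\Log-\psi$ takes values in $[0,Cs]$ and has mean $O(s\epsilon)$, so it satisfies the same bound.

\medskip
\emph{Part (i).} Corollary \ref{cor:domination} and Proposition \ref{prop:skeleton} give $\psi\leq\phi_t+Cs\epsilon^{1/(m+1)}$ on $X_t$. For the opposite bound it suffices, by (\ref{eqn:transfer}), to prove
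\begin{equation}\label{eqn:goal}
\phi_t(q)\leq s\,\phi_0(\Log q)+Cs\epsilon^{1/(n+1)},\qquad\forall q\in X_t .
\end{equation}
Here $\Log q$ may be far from the essential skeleton.

Let $\delta=C_3\epsilon^{1/(n+1)}$, where $C_3$ is large; the constants below do not depend on $C_3$. By (\ref{eqn:tail}), (\ref{eqn:two}) and Proposition \ref{prop:skeleton}, $\mu_t(w<-\delta s)\leq\epsilon$. Let $\vartheta$ equal $1$ on $(-\infty,-2\delta s]$ and $0$ on $[-\delta s,\infty)$, and be linear in between. Then
\[
\int\vartheta(w)\,(\MA(\psi)-\mu_t)=\frac1V\int|\vartheta'(w)|\,dw\wedge d^cw\wedge\Sigma\leq\frac{\mathcal{I}}{\delta s},
\]
and therefore
\begin{equation}\label{eqn:mass}
\MA(\psi)(w<-2\delta s)\leq C\epsilon/\delta .
\end{equation}

Place $q$ in a chart with $|z_i(q)|<r$. Put $r_i=|z_i(q)|\geq|t|$ for $1\leq i\leq k$, and $r_i=1$ for $i>k$. The function
\[
\chi=\frac{1}{2A}\log\Big(1+|G|_h^2+\sum_{i=1}^nr_i^{-2}|G_i|_h^2\Big)
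\]
is smooth and $\omega$-psh on all of $X_t$, with $0\leq\chi\leq Cs$. On $B(q)$, the form $A\omega_\chi$ is the pullback of a Fubini-Study form by a map with bounded affine coordinates, among which are the $z_i/r_i$. Hence $\MA(\chi)\geq C^{-1}dvol_{g_b}$ on $B(q)$.

Choose $C_4$ with $|\chi-\phi_t|\leq C_4s$, and put $u=(1-\delta)\phi_t+\delta\chi-(C_4+2)\delta s$. Then
\[
\{w<-(2C_4+2)\delta s\}\subset\{\psi<u\}\subset\{w<-2\delta s\}.
\]
Since $\MA(u)\geq\delta^n\MA(\chi)$, the comparison principle on $\{\psi<u\}$ and (\ref{eqn:mass}) give
\[
\MA(\chi)\big(w<-(2C_4+2)\delta s\big)\leq C\epsilon\,\delta^{-n-1}=C\,C_3^{-n-1}.
\]
So if $C_3$ is large, on at least two thirds of $B(q)$ we have
\[
\phi_t\leq\psi+C\delta s\leq s\,\phi_0(\Log q)+C\delta s .
\]
By (\ref{eqn:localSkoda}), on at least two thirds of $B(q)$ we also have
\[
\phi_t\geq s\,\phi_t^\sharp(\Log q)-C\geq\phi_t(q)-C .
\]
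These two sets meet, which proves (\ref{eqn:goal}) and Theorem \ref{thm:main}.\qed

\subsection{Proof of Corollary \ref{cor:SYZ}}

Over an open $n$-face of $Sk(X)$ we pass to the universal cover, with coordinates $\zeta_i=-s^{-1}\log z_i$. Put $u_t=(\phi_t+\phi_h)/s$ and $u_0=\phi_0(\operatorname{Re}\zeta)$. The semi-flat metric is $dd^cu_0$.

We use the following result of \cite{Li26}, whose hypothesis is verified in \cite{BL}. There is an open set $O$ of full measure in the open $n$-faces, on which $\phi_0$ is smooth with positive definite Hessian, and over which $u_t\to u_0$ in $C^\infty_{loc}$.

By (\ref{eqn:Omega}) and (\ref{eqn:Vol}), $\log\det(\partial\bar\partial u_t)$ equals a constant independent of $t$, up to $O(1/s)$ in $C^k_{loc}$. Thus $u_t-u_0$ solves a linear equation which is locally uniformly elliptic, with uniformly smooth coefficients and right hand side $O(1/s)$. By Theorem \ref{thm:main}(iii) and periodicity in $\operatorname{Im}\zeta$, its $L^2$-norm on boxes of fixed size is $O(s^{-1/2})$. Interior elliptic estimates give the same bound in every $C^k$.\qed

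\section{Discussions}\label{sect:discussion}

The reference metric and the logarithm map make $\phi_t/s$ and $\phi_{0,t}$ ambiguous at order $1/s$. The best statement one can hope for is therefore the following.

\begin{Question}
Is $\sup_{X_t}|\phi_t/s-\phi_{0,t}|=O(1/s)$ for every polarised degeneration of CY manifolds?
\end{Question}

We have not settled this. Apart from the logarithm for $m<n$, the whole loss occurs in passing from the energy to the potential. The arithmetic argument controls the full determinant $D$, which amounts to an average over all sections. An error of depth $\delta$ near a single point of $\Delta$ may contribute as little as $\delta^{n+1}$ to this average. To improve the exponent by this method, one would need a version of Proposition \ref{prop:lower} for the sections concentrated near a given point.

The CY condition plays no role in Section \ref{sect:det}. The comparison of $\log|D|$ with its tropicalisation holds for any polarised semistable degeneration, on average over the parameters. Ricci-flatness is what allows Lemma \ref{lem:super} to pass from this average to the given fibre.

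\begin{thebibliography}{99}

\bibitem{BB} R. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. 181 (2010).

\bibitem{BL} H. Blum, Y. Liu, Valuative independence for Calabi-Yau varieties, arXiv:2604.27890.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem{BE} S. Boucksom, D. Eriksson, Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, Adv. Math. 378 (2021).

\bibitem{BFJ1} S. Boucksom, C. Favre, M. Jonsson, Singular semipositive metrics in non-Archimedean geometry, J. Algebraic Geom. 25 (2016).

\bibitem{BFJ2} S. Boucksom, C. Favre, M. Jonsson, Solution to a non-Archimedean Monge-Amp\`ere equation, J. Amer. Math. Soc. 28 (2015).

\bibitem{BJ} S. Boucksom, M. Jonsson, Tropical and non-Archimedean limits of degenerating families of volume forms, J. \'Ec. polytech. Math. 4 (2017).

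\bibitem{BCS} M. Braun, Y.-J. Choi, G. Schumacher, K\"ahler forms for families of Calabi-Yau manifolds, arXiv:1702.07886.

\bibitem{BGJKM} J. I. Burgos Gil, W. Gubler, P. Jell, K. K\"unnemann, F. Martin, Differentiability of non-archimedean volumes and non-archimedean Monge-Amp\`ere equations, Algebr. Geom. 7 (2020).

\bibitem{GW} M. Gross, P. M. H. Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000).

\bibitem{Kol} S. Ko\l odziej, The complex Monge-Amp\`ere equation, Acta Math. 180 (1998).

\bibitem{LiFermat} Y. Li, Strominger-Yau-Zaslow conjecture for Calabi-Yau hypersurfaces in the Fermat family, Acta Math. 229 (2022).

\bibitem{LiSkoda} Y. Li, Uniform Skoda integrability and Calabi-Yau degeneration, Anal. PDE 17 (2024).

\bibitem{Li25} Y. Li, Degeneration of Calabi-Yau metrics and canonical basis, arXiv:2505.11087.

\bibitem{Li26} Y. Li, Valuative independence and metric SYZ conjecture, arXiv:2605.00516.

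\bibitem{LT} Y. Li, V. Tosatti, Diameter bounds for degenerating Calabi-Yau metrics, J. Differential Geom. 127 (2024).

\bibitem{Mor} A. Moriwaki, The continuity of Deligne's pairing, Internat. Math. Res. Notices (1999).

\bibitem{NX} J. Nicaise, C. Xu, The essential skeleton of a degeneration of algebraic varieties, Amer. J. Math. 138 (2016).

\bibitem{PR} M. Passare, H. Rullg\aa rd, Amoebas, Monge-Amp\`ere measures, and triangulations of the Newton polytope, Duke Math. J. 121 (2004).

\bibitem{RY} N. Roytwarf, Y. Yomdin, Bernstein classes, Ann. Inst. Fourier 47 (1997).

\bibitem{Sch} G. Schumacher, Positivity of relative canonical bundles and applications, Invent. Math. 190 (2012).

\bibitem{SZ} S. Sun, R. Zhang, Complex structure degenerations and collapsing of Calabi-Yau metrics, arXiv:1906.03368.

\bibitem{ZY} J.-Q. Zhong, H.-C. Yang, On the estimate of the first eigenvalue of a compact Riemannian manifold, Sci. Sinica Ser. A 27 (1984).

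\end{thebibliography}

\end{document}
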